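\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\tE}{\tilde E}
\newcommand{\tf}{\tilde f}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Reduced boundaries of spaces of Blaschke products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37F44, 37F46, 37F31, 30J10}
\keywords{Blaschke product, Bers slice, straightening, parabolic implosion}

\begin{abstract}
Mating with a fixed Blaschke product gives the space of Blaschke products of degree $d$ a compactification by rational maps, the dynamical counterpart of the Bers compactification.
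We prove that for $d\geq 3$ the natural map between the embeddings with two distinct basepoints never extends continuously to the boundary.
Once each quasi-conformal conjugacy class in the boundary is collapsed to a point, it always extends to a homeomorphism.
This answers two questions of McMullen.
Both results hold with arbitrary real-analytic expanding circle maps, up to analytic conjugacy, as basepoints.
\end{abstract}
\maketitle

\section{Introduction}
In 1985, Douady and Hubbard showed that a polynomial-like map with connected Julia set is assembled from two independent pieces of data: its dynamics on the filled Julia set, and an expanding circle map describing the dynamics outside (\cite{DH}).
For Blaschke products this becomes an analogue of simultaneous uniformisation (McMullen \cite{McA}).
Two Blaschke products $A$ and $B$ of degree $d$, each with an attracting fixed point in the disc, can be mated to a rational map $F(A,B)$.
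Its Julia set is a Jordan curve, and it acts as $A$ on one side and as $B$ on the other.
Holding $A$ fixed and letting $B$ vary, one obtains a relatively compact family, and hence a boundary for the space of Blaschke products with basepoint $A$.
When $A=z^d$, this family is the central hyperbolic component of polynomials of degree $d$.

For Teichm\"uller space, Kerckhoff and Thurston \cite{KT} discovered that the Bers boundary depends on its basepoint.
Thurston conjectured that the dependence disappears when quasi-conformally conjugate boundary groups are identified, and Ohshika \cite{Oh} proved this.
In the problem list which records Thurston's conjecture, McMullen \cite{McP} raised the corresponding questions for Blaschke products.
Does the natural map $F(A,B)\mapsto F(\tilde A,B)$ fail to extend to the boundaries when $d\geq 3$?
Is the quotient of the boundary by quasi-conformal conjugacy independent of the basepoint?
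The boundary of the central component has since been studied in depth by Luo \cite{Lu} and by Cao, Wang and Yin \cite{CWY}, and related continuity problems for correspondences were raised by Luo, Mj and Mukherjee \cite{LMM}.
To our knowledge, the two questions have remained open.
We shall answer both affirmatively.

Our starting point is Ohshika's idea that a change of basepoint can move a boundary point only within its quasi-conformal class, so that these classes are what should be collapsed.
In \S\ref{sec:basic} we define the reduced boundary in this way and show that it is independent of the basepoint (Theorem \ref{independence}).
This is the easier of the two results.
The compactness argument it needs is essentially in \cite{DH}.

The main result, proved in \S\ref{sec:detection}, is that the motion inside the collapsed classes determines the basepoint.
For every $d\geq 3$ and \emph{every} pair $A\neq\tilde A$, the natural map has no continuous extension (Corollary \ref{Blaschke}).
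More generally, the basepoints may be any real-analytic expanding circle maps, and the natural map then extends exactly when their marked conjugacy is analytic (Theorem \ref{main}).

Parabolic implosion has been known as a source of discontinuity since the cubic-like example of Douady and Hubbard \cite{DH}.
The closest earlier result is that of Inou \cite{In}, who proved discontinuity for straightening maps of renormalisable polynomials of higher degree; see also Inou--Mukherjee \cite{IM}.
We borrow from Inou the plan of showing that continuity forces an analytic conjugacy.
His argument compares multipliers of repelling cycles, using perturbations which range over the connectedness locus.
Here the perturbations must stay in one hyperbolic component, and we use a different invariant.
We approach a parabolic map along horocycles, and record the relative position of two critical points in the linearising coordinate.
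In the limit this gives a holomorphic function of the phase of the approach.
Its Taylor coefficients determine those of the horn map, one after another.
In \S\ref{sec:rigidity} we show that the horn map, in turn, determines the basepoint.

\section{Preliminaries}
\subsection{External maps and Blaschke products}
Let $\D$ be the unit disc, $\T$ its boundary, and $\D^*=\hat\C\setminus\overline\D$.
Fix $d\geq 2$.
An {\sl external map} is a real-analytic orientation-preserving covering $E:\T\to\T$ of degree $d$ with $E(1)=1$ and $|E'|>1$.

Two external maps $E,\tE$ are conjugate by a unique orientation-preserving homeomorphism $\varphi$ fixing $1$.
We call them {\sl equivalent} if $\varphi$ is a real-analytic diffeomorphism.
By pulling back a diffeomorphism between fundamental annuli, one extends $\varphi$ to a quasi-conformal homeomorphism $\theta$ of $\D^*$ which fixes $\infty$ and satisfies $\theta\circ E=\tE\circ\theta$ near $\T$ (see \cite{DH}).
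We fix such a $\theta$ for each pair, and take the identity when $E=\tE$.

Let $\cB_d$ be the space of Blaschke products of degree $d$ fixing $0$ and $1$.
Each of them restricts to an external map for which Lebesgue measure is invariant and ergodic.
Two elements of $\cB_d$ are equivalent only if they are equal (Shub--Sullivan \cite{SS}).
Indeed, an analytic $\varphi$ must preserve Lebesgue measure by ergodicity, and is therefore the identity.

\subsection{Slices and straightening}
A {\sl polynomial-like map} of degree $d$ is a proper holomorphic map $f:U\to V$ of degree $d$ between discs $U\Subset V$ in $\C$.
Its filled Julia set $K_f$ consists of the points which never leave $U$, and its Julia set is $J_f=\partial K_f$.
We identify two such maps if they have the same filled Julia set and agree near it.

For an external map $E$, let $\cC_E$ be the set of polynomial-like maps $f$ of degree $d$ with $f(0)=0$ for which there is a conformal map $\psi_f:\D^*\to\hat\C\setminus K_f$ satisfying
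\[
\psi_f(z)=z+O(1)\ \text{ at }\infty,\qquad f\circ\psi_f=\psi_f\circ E\ \text{ near }\T .
\]
Every $f\in\cC_E$ is defined on $K_f\cup\psi_f(\{1<|z|<\rho\})$, where $\rho>1$ depends only on $E$.
We give $\cC_E$ the topology of locally uniform convergence of $\psi_f$.
The maps $\psi_f$ omit $0$, so they form a normal family.
If $\psi_{f_k}\to\psi$, the maximum principle shows that $f_k$ converges, locally uniformly inside the curve $\psi(\{|z|=\rho\})$, to a map $f\in\cC_E$ with $\psi_f=\psi$.
Thus $\cC_E$ is compact and metrisable.

The {\sl slice} $\cH_E$ is the open subset of $\cC_E$ where $0$ is attracting and its immediate basin contains all $d-1$ critical points.
Its boundary is $\partial_E=\overline{\cH_E}\setminus\cH_E$.

For $A\in\cB_d$, the formula $f=\psi_f\circ A\circ\psi_f^{-1}$ extends every $f\in\cC_A$ to a rational map of degree $d$, and our topology is the usual one on rational maps.
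The slice $\cH_A$ consists of the matings $F(A,B)$ with $B\in\cB_d$.
Here $B$ represents $f$ on the basin of $0$, under the Riemann map sending $0$ to $0$ and $1$ to $\psi_f(1)$.
In particular, $\cC_{z^d}$ consists of the monic polynomials which fix $0$ and have connected Julia set.

A {\sl marked conjugacy} from $f\in\cC_E$ to $\tf\in\cC_{\tE}$ is a quasi-conformal homeomorphism $h$ of $\hat\C$ such that
\[
h(0)=0,\qquad h\circ\psi_f=\psi_{\tf}\circ\theta\ \text{ on }\D^*,\qquad h\circ f=\tf\circ h\ \text{ near }K_f .
\]
With our normalisations, the mating and uniqueness theorems of \cite[Chapter I]{DH} read as follows.

\begin{theorem}[Douady--Hubbard]\label{DH}
For each $f\in\cC_E$, there is a unique pair consisting of a map $\chi(f)=\chi_{E,\tE}(f)\in\cC_{\tE}$ and a marked conjugacy $h_f$ from $f$ to $\chi(f)$ with $\bar\partial h_f=0$ almost everywhere on $K_f$.
Neither $\chi(f)$ nor $h_f|K_f$ depends on the choice of $\theta$.
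\end{theorem}

It follows that $\chi_{E_2,E_3}\circ\chi_{E_1,E_2}=\chi_{E_1,E_3}$, and that the conjugacies compose in the same way on filled Julia sets.
The dilatation of $h_f$ is that of $\theta$.
The bijection $\chi:\cH_E\to\cH_{\tE}$ is called the {\sl natural map}.
For Blaschke basepoints it is $F(A,B)\mapsto F(\tilde A,B)$.

\subsection{Simple cusps and horn maps}\label{ss:horn}
We call $f\in\cC_E$ a {\sl simple cusp} if $f(z)=z+az^2+\cdots$ with $a\neq0$, and the immediate parabolic basin of $0$ contains all the critical points.
A marked conjugacy takes a simple cusp to a simple cusp, since the multiplicity of a fixed point is a topological invariant.

If $f$ lies in $\cH_E$ or is a simple cusp, we denote the immediate basin of $0$ by $\Omega_f$.
In both cases $\Omega_f$ is the interior of $K_f$, and $J_f$ is a Jordan curve of area zero.
For polynomials this is classical (\cite{Or}, \cite{Ur}), and Theorem \ref{DH} gives the general case.

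The following facts about a simple cusp $f$ can be found in \cite{Mi} and \cite{Sh}.
There is an attracting Fatou coordinate $\Phi_f:\Omega_f\to\C$ with $\Phi_f\circ f=\Phi_f+1$.
It is injective on a forward invariant petal which every orbit in $\Omega_f$ enters.
It is unique up to an additive constant, and is preserved by conformal conjugacies of the basin.
For large $M$, there is a holomorphic repelling parametrisation
\[
\Psi_f:\{\Re\zeta<-M\}\cup\{\Im\zeta>M\}\to\C,\qquad \Psi_f(\zeta+1)=f(\Psi_f(\zeta)).
\]
It is univalent on the left half-plane, whose image contains all points near $0$ outside $K_f$, and it maps the upper half-plane into $\Omega_f$.
Given $\Phi_f$, we normalise $\Psi_f$ so that $\Phi_f(\Psi_f(\zeta))-\zeta\to0$ as $\Im\zeta\to+\infty$.
Put $w_f=e^{2\pi i\Phi_f}$.
The {\sl horn map} is the germ
\[
g_f(u)=u+a_2(f)u^2+a_3(f)u^3+\cdots,\qquad g_f(e^{2\pi i\zeta})=w_f(\Psi_f(\zeta)).
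\]
Changing the constant in $\Phi_f$ conjugates $g_f$ by a linear map.

These objects vary continuously.
Suppose that maps $f_j(z)=z+O(z^2)$ converge to $f$ uniformly near $K_f$.
Then each compact subset of $\Omega_f$ lies in the immediate parabolic basin of $f_j$ for large $j$.
If the Fatou coordinates are normalised to converge at one point, then $\Phi_{f_j}\to\Phi_f$ locally uniformly, and $g_{f_j}\to g_f$ uniformly on a fixed disc about $0$.

\subsection{Parabolic implosion}
Let $f$ be a simple cusp, and let $\tau=e^{-2\pi i\sigma}$ with $\Im\sigma<0$, so that $0<|\tau|<1$.
We say that holomorphic maps $f_k$ converge to $f$ {\sl with phase $\tau$} if they converge uniformly near $K_f$, fix $0$, and satisfy
\[
f_k'(0)=e^{2\pi i\alpha_k},\qquad 1/\alpha_k=n_k+\sigma,
\]
for integers $n_k\to+\infty$.
Then $0$ is an attracting fixed point of $f_k$.
We use the theory of perturbed Fatou coordinates, due to Douady, Lavaurs and Shishikura, in the following form (see \cite{Do}, \cite[\S3]{Sh} and \cite[\S4 and Appendix]{ShH}).

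\begin{theorem}\label{implosion}
There is $r_0>0$ with the following property.
If $f_k\to f$ with phase $\tau$, then for large $k$ there is a crescent-shaped fundamental domain $C_k$ for $f_k$, having $0\notin C_k$ as one of its tips.
There is also a holomorphic coordinate $u_k$ identifying $C_k/f_k$ with $\C^*$, such that the following hold.
\begin{enumerate}
\item A point $z\in C_k$ tends to $0$ exactly when $u_k(z)\to0$, and then $du_k/u_k=(1+o(1))\,\alpha_k^{-1}dz/z$.
\item Every point of $C_k$ with $|u_k|<r_0$ returns to $C_k$.
In the coordinate $u_k$ the return map is $\tau g_k$, where $g_k(u)=u+O(u^2)$ is holomorphic on $\{|u|<r_0\}$ and $g_k\to g_f$ there.
\item Given a compact subset of $\Omega_f$, for large $k$ each of its points $z$ is carried into $C_k$ by an iterate of $f_k$, and arrives with coordinate $\tau w_k(z)$.
Here $w_k$ is holomorphic and $w_k\to w_f$ locally uniformly.
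\end{enumerate}
One value of $r_0$ serves for all simple cusps close to $f$, if their Fatou coordinates are normalised to be close to $\Phi_f$.
\end{theorem}

\section{Definition and basic properties of the reduced boundary}\label{sec:basic}
\begin{definition}
For $f_1,f_2\in\partial_E$, write $f_1\sim f_2$ if there is a marked conjugacy from $f_1$ to $f_2$.
The {\sl reduced boundary} with basepoint $E$ is $\partial_E^{\mathrm{red}}=\partial_E/\!\sim$.
The {\sl reduced compactification} is $\cH_E\cup\partial_E^{\mathrm{red}}$, with the quotient topology from $\overline{\cH_E}$.
\end{definition}

For a Blaschke basepoint, $f_1\sim f_2$ means that the two rational maps are quasi-conformally conjugate by a map which fixes $0$ and is the marked conformal identification on the basin of $\infty$.

\begin{theorem}\label{independence}
For any external maps $E$ and $\tE$ of the same degree, the natural map extends to a homeomorphism from $\cH_E\cup\partial_E^{\mathrm{red}}$ to $\cH_{\tE}\cup\partial_{\tE}^{\mathrm{red}}$.
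\end{theorem}

We first need a lemma on limits of conjugacies.
Its first half is the compactness argument of \cite[Chapter II]{DH}.

\begin{lemma}\label{limit}
Let $h_k$ be marked conjugacies from $f_k\in\cC_E$ to $\tf_k\in\cC_{\tE}$ with uniformly bounded dilatation, and suppose that $f_k\to f$.
\begin{enumerate}
\item Along a subsequence, $\tf_k$ converges to some $\tf$, and $h_k$ converges uniformly to a marked conjugacy $h$ from $f$ to $\tf$.
\item Suppose that $f$ lies in $\cH_E$ or is a simple cusp, and that $h_k$ is holomorphic near any given compact subset of $\Omega_f$ for large $k$.
Then $\tf_k\to\chi(f)$ and $h_k\to h_f$.
\end{enumerate}
\end{lemma}
\begin{proof}
By compactness we may assume that $\tf_k\to\tf$.
The map $h_k$ fixes $0$ and $\infty$, and sends $\psi_{f_k}(2)$ to $\psi_{\tf_k}(\theta(2))$.
Both of these points converge in $\C^*$.
Hence a subsequence of $\{h_k\}$ converges uniformly to a quasi-conformal homeomorphism $h$, and $h\circ\psi_f=\psi_{\tf}\circ\theta$.
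The equation $h_k\circ f_k=\tf_k\circ h_k$ holds inside the curve $\psi_{f_k}(\{|z|=\rho\})$, for some $\rho>1$ independent of $k$.
It therefore passes to the limit on a neighbourhood of $K_f$.
This proves (1).

Under the assumptions of (2), every such limit $h$ is holomorphic on $\Omega_f$.
Since $J_f$ has area zero, we have $\bar\partial h=0$ almost everywhere on $K_f$.
Theorem \ref{DH} gives $h=h_f$ and $\tf=\chi(f)$.
\end{proof}

Compact subsets of $\Omega_f$ persist under perturbation within $\cH_E$, and also within the set of simple cusps.
So we obtain the following.

\begin{corollary}\label{continuity}
The maps $f\mapsto\chi(f)$ and $f\mapsto h_f$ are continuous on $\cH_E$.
Their restrictions to the set of simple cusps are also continuous.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{independence}]
Let
\[
\cR\subset\overline{\cH_E}\times\overline{\cH_{\tE}}
\]
be the closure of the graph of the natural map.
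Its two projections are continuous surjections between compact Hausdorff spaces, and hence are quotient maps.
Composing them with the collapsing maps, we obtain quotient maps from $\cR$ onto the two reduced compactifications.
It suffices to show that these have the same fibres.

By Corollary \ref{continuity}, applied to $\chi$ and to its inverse, a point of $\cR$ lies either on the graph or in $\partial_E\times\partial_{\tE}$.
Over the slices the fibres are therefore single points.
Let $(f_1,\tf_1)$ and $(f_2,\tf_2)$ be points of $\cR$ in $\partial_E\times\partial_{\tE}$.
Lemma \ref{limit} gives marked conjugacies $h_j$ from $f_j$ to $\tf_j$.
A homeomorphism $h$ is a marked conjugacy from $f_1$ to $f_2$ if and only if $h_2\circ h\circ h_1^{-1}$ is one from $\tf_1$ to $\tf_2$, because the two occurrences of $\theta$ cancel.
Thus $f_1\sim f_2$ if and only if $\tf_1\sim\tf_2$.
\end{proof}

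We keep the notation $\cR$ for the rest of the paper.
The maps $\tf$ with $(f,\tf)\in\cR$ are the cluster values of the natural map at $f$.
We have just seen that, for $f\in\partial_E$, they all lie in one class.

\section{Rigidity of horn maps}\label{sec:rigidity}
Let $f\in\cC_E$ be a simple cusp, and put $\tf=\chi(f)$.
Since $h_f$ is conformal on $\Omega_f$, we can choose the Fatou coordinates so that $\Phi_{\tf}\circ h_f=\Phi_f$.
We call such a choice {\sl matched}.
For matched coordinates, set
\[
n(f)=\inf\{n\geq2\mid a_n(f)\neq a_n(\tf)\}.
\]
This does not depend on the remaining common constant.

\begin{theorem}\label{rigidity}
If $n(f)=\infty$ for some simple cusp $f\in\cC_E$, then $E$ and $\tE$ are equivalent.
\end{theorem}

Passing from the invariants of a parabolic germ to a conjugacy across the Julia set is a known technique; compare Lomonaco--Mukherjee \cite{LM}.
We give the argument in the form we need.

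\begin{proof}
Write $h=h_f$, and use the same $M$ for $f$ and $\tf$.
By assumption $g_f=g_{\tf}$.
With our normalisation of the repelling parametrisations, this gives
\[
\Phi_{\tf}\circ h\circ\Psi_f=\Phi_f\circ\Psi_f=\Phi_{\tf}\circ\Psi_{\tf}\qquad\text{on }\{\Im\zeta>M\}.
\]
Take a small closed disc in this half-plane.
For large $m$, the iterate $\tf^m$ carries both of its images, under $h\circ\Psi_f$ and under $\Psi_{\tf}$, into the petal on which $\Phi_{\tf}$ is injective.
Hence $h(\Psi_f(\zeta+m))=\Psi_{\tf}(\zeta+m)$ for $\zeta$ in the disc.
Let $W$ be the component of $\Psi_f^{-1}(\Omega_f)$ containing the upper half-plane.
By the identity theorem,
\begin{equation}\label{eq:agree}
h\circ\Psi_f=\Psi_{\tf}\qquad\text{on }W .
\end{equation}

The half-plane $\{\Re\zeta<-M\}$ meets $W$, and its image under $\Psi_f$ is not contained in $K_f$.
So it contains a boundary point $\zeta_0$ of $W$.
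Then $z_0=\Psi_f(\zeta_0)$ lies on $J_f$, and $H=\Psi_{\tf}\circ\Psi_f^{-1}$ is conformal near $z_0$.
Since $J_f$ is a Jordan curve, $z_0$ has arbitrarily small neighbourhoods $N$ for which $N\cap\Omega_f$ is connected.
The set $\Psi_f^{-1}(N\cap\Omega_f)$, taken near $\zeta_0$, is connected and meets $W$, so it lies in $W$.
By \eqref{eq:agree} and continuity, $H=h$ on $N\cap K_f$.

Now $h(N\cap K_f)$ is a neighbourhood of $h(z_0)$ in $K_{\tf}$, and $H$ is injective.
After shrinking $N$, it follows that $H$ maps $N\setminus K_f$ into the complement of $K_{\tf}$.
The maps $\psi_f$ and $\psi_{\tf}$ extend to homeomorphisms of $\overline{\D^*}$, and $h\circ\psi_f=\psi_{\tf}\circ\varphi$ on $\T$.
Therefore $\psi_{\tf}^{-1}\circ H\circ\psi_f$ is a conformal map on a one-sided neighbourhood of an arc $I\subset\T$, with boundary values $\varphi|I$.
By the reflection principle, $\varphi|I$ is real-analytic with non-vanishing derivative.

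Finally, $E^m(I)=\T$ for some $m$, and $\varphi\circ E^m=\tE^m\circ\varphi$.
Since $E^m$ and $\tE^m$ are analytic local diffeomorphisms, $\varphi$ is real-analytic with non-vanishing derivative everywhere.
\end{proof}

\section{Detecting the basepoint on the boundary}\label{sec:detection}
We call a simple cusp $f$ {\sl generic} if it has critical points $c_1,c_2$ with $|w_f(c_1)|\neq|w_f(c_2)|$.
This is an open condition among simple cusps, and it is preserved by $\chi$.

\begin{theorem}\label{main}
Let $d\geq3$.
The natural map $\cH_E\to\cH_{\tE}$ extends continuously to $\overline{\cH_E}$ if and only if $E$ and $\tE$ are equivalent.

More precisely, generic simple cusps exist in $\cC_E$, and they all lie in $\partial_E$.
If $E$ and $\tE$ are not equivalent, the natural map has at least two cluster values at each point of a dense subset of them.
\end{theorem}

For Blaschke basepoints, the failure persists after passing to conjugacy classes of rational maps.

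\begin{corollary}\label{Blaschke}
Let $d\geq3$, and let $A\neq\tilde A$ be points of $\cB_d$.
There are sequences $\{B_k\}$ and $\{B_k^*\}$ in $\cB_d$ such that $F(A,B_k)$ and $F(A,B_k^*)$ converge to the same rational map, whereas $F(\tilde A,B_k)$ and $F(\tilde A,B_k^*)$ converge to maps which are not M\"obius conjugate.
\end{corollary}

The proofs need four lemmas.
We begin with the existence of generic simple cusps.

\begin{lemma}\label{existence}
If $d\geq3$, then $\cC_{z^d}$ contains a generic simple cusp, and hence so does every $\cC_E$.
\end{lemma}
\begin{proof}
Choose $b$ with $db^{d-1}=1$.
The polynomial $P_0(z)=(z+b)^d-b^d$ is a simple cusp, since the immediate basin must contain its only critical point $-b$.
For small $t$, let $b_t$ be the solution of $d(b_t-t)b_t^{d-2}=1$ near $b$, and define $P_t$ by
\[
P_t(0)=0,\qquad P_t'(z)=d(z+b_t-t)(z+b_t)^{d-2}.
\]
Then $P_t'(0)=1$, and $P_t$ is a simple cusp by \S\ref{ss:horn}.
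Its critical points are $c_1=-b_t$ and $c_2=-b_t+t$, and integration gives $P_t(c_2)-P_t(c_1)=-t^d/(d-1)$.

The orbit of the critical value $P_0(-b)$ contains no critical point, so $\Phi_{P_0}'$ does not vanish at $P_0(-b)$.
Consequently
\[
\Phi_{P_t}(c_2)-\Phi_{P_t}(c_1)=\Phi_{P_t}(P_t(c_2))-\Phi_{P_t}(P_t(c_1))=Ct^d(1+o(1))
\]
with $C\neq0$.
This is non-real for suitable small $t$, and then $P_t$ is generic.
\end{proof}

We next study how the linearising map of $\tau g$ depends on $\tau$.
Let $g(u)=u+\sum_{m\geq2}a_mu^m$ be holomorphic near $\{|u|\leq r\}$, and suppose that
\begin{equation}\label{eq:small}
|g(u)/u-1|<1/2\qquad\text{for }|u|\leq r .
\end{equation}
For $|\tau|\leq1/2$, the iterates $u_m=(\tau g)^{\circ m}(u)$ satisfy $|u_m|\leq(3/4)^m|u|$.
Set
\[
L_\tau(u)=u\prod_{m\geq0}\frac{g(u_m)}{u_m}.
\]
The Schwarz lemma gives $|\log(g(u)/u)|\leq|u|/r$.
So the product converges uniformly, depends continuously on $g$, and is holomorphic in $(\tau,u)$, with $|\log(L_\tau(u)/u)|\leq4$.
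For $\tau\neq0$ it is the Koenigs map of $\tau g$, that is, $L_\tau(\tau g(u))=\tau L_\tau(u)$.
For $\tau=0$ it equals $g$.

\begin{lemma}\label{expansion}
Suppose that $g$ and $\tilde g$ satisfy \eqref{eq:small}, and that $a_m=\tilde a_m$ for $m<n$.
Then, as $(\tau,u)\to(0,0)$,
\[
\log\frac{L_\tau(u)}{\tilde L_\tau(u)}=u^{n-1}\bigl(a_n-\tilde a_n+O(|\tau|+|u|)\bigr),
\]
where the implied constant depends only on $r$ and $n$.
\end{lemma}
\begin{proof}
The left side is holomorphic on the bidisc $\{|\tau|<1/2,\ |u|<r\}$, and is bounded by $8$.
The maps $g$ and $\tilde g$ agree modulo $u^n$, and hence so do the iterates of $\tau g$ and $\tau\tilde g$.
By the product formula, the left side is divisible by $u^{n-1}$.
The quotient is bounded by $8r^{1-n}$.
Its value at $(0,0)$ is $a_n-\tilde a_n$, because $L_0=g$ and $\tilde L_0=\tilde g$.
The Schwarz lemma completes the proof.
\end{proof}

For a simple cusp $f$, fix $r<r_0$ such that $g_f$ satisfies \eqref{eq:small}, and write $L_{f,\tau}$ for the corresponding function.
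The same $r$ works for all nearby simple cusps.
Put
\[
\Omega_f^\tau=\{z\in\Omega_f\mid |\tau w_f(z)|<r\}.
\]
These open sets exhaust $\Omega_f$ as $\tau\to0$.

\begin{lemma}\label{forms}
Suppose that $f_k\to f$ with phase $\tau$, where $|\tau|\leq1/2$.
Let $\kappa_k$ be a Koenigs function of $f_k$ on the basin of $0$.
Then every compact subset of $\Omega_f^\tau$ lies in this basin for large $k$, and
\[
\eta_k:=\frac1{\alpha_k}\frac{d\kappa_k}{\kappa_k}\ \longrightarrow\ d\log L_{f,\tau}(\tau w_f)
\]
locally uniformly on $\Omega_f^\tau$.
\end{lemma}
\begin{proof}
We use the notation of Theorem \ref{implosion}.
For large $k$, the map $g_k$ satisfies \eqref{eq:small}.
Let $L_k$ be the Koenigs map of $\tau g_k$, so that $L_k\to L_{f,\tau}$.

A point of $C_k$ with $|u_k|<r$ returns to $C_k$ infinitely often, with coordinates tending to $0$.
By part (1) of the theorem, these returns approach the attracting fixed point, so the point lies in its basin.
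Its orbit never lands on $0$, and hence $\eta_k$ is holomorphic there.

Since $f_k^*\eta_k=\eta_k$, the form $\eta_k$ descends to a holomorphic form on $\{0<|u|<r\}$ which is invariant under the return map $\tau g_k$.
By (1) again, it equals $(1+o(1))\,du/u$ as $u\to0$.
Thus $\eta_k-d\log L_k$ extends holomorphically across $u=0$.
This difference is invariant under the contraction $\tau g_k$, so it vanishes.

By part (3), a compact subset of $\Omega_f^\tau$ is carried into $C_k\cap\{|u_k|<r\}$ for large $k$.
It therefore lies in the basin, and $\eta_k=d\log L_k(\tau w_k)$ near it.
Letting $k\to\infty$ gives the assertion.
\end{proof}

This leads to our invariant.
Given critical points $c_1,c_2$ of a simple cusp $f$, normalise $\Phi_f(c_1)=0$ and put $v=w_f(c_2)$.
For small $\tau\neq0$, define
\[
R(f,c_1,c_2;\tau)=\frac{L_{f,\tau}(\tau v)}{L_{f,\tau}(\tau)} .
\]
If $\gamma$ is a path in $\Omega_f^\tau$ from $c_1$ to $c_2$, Lemma \ref{forms} shows that
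\begin{equation}\label{eq:period}
R(f,c_1,c_2;\tau)=\lim_{k\to\infty}\exp\int_\gamma\eta_k .
\end{equation}

Now let $P\in\cC_{z^d}$ be a simple cusp.
For each small $\tau=e^{-2\pi i\sigma}$, consider the polynomials
\[
P_k(z)=P(z)+\bigl(e^{2\pi i/(k+\sigma)}-1\bigr)z ,
\]
which converge to $P$ with phase $\tau$.

\begin{lemma}\label{transfer}
If $\tau$ is small, then $P_k\in\cH_{z^d}$ for large $k$.
For each such $\tau$, let $f_\tau$ and $h_\tau$ be limits of $\chi_{z^d,E}(P_k)$ and $h_{P_k}$ along a common subsequence.
Then $f_\tau$ is a simple cusp, and as $\tau\to0$ we have
\[
f_\tau\to\chi_{z^d,E}(P),\qquad h_\tau\to h_P .
\]
Moreover, for any critical points $c_1,c_2$ of $P$ and all sufficiently small $\tau$,
\begin{equation}\label{eq:invariant}
R(f_\tau,h_\tau(c_1),h_\tau(c_2);\tau)=R(P,c_1,c_2;\tau).
\end{equation}
\end{lemma}
\begin{proof}
Choose a compact connected set $Y\subset\Omega_P$ whose interior contains all the critical points, as well as some point together with its image.
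For small $\tau$ we have $Y\subset\Omega_P^\tau$.
By Lemma \ref{forms}, $Y$ lies in the basin of $0$ for $P_k$ when $k$ is large.
Since $P_k(Y)$ meets $Y$, the component of the basin containing $Y$ is fixed, so it is the immediate basin.
It contains all the critical points of $P_k$.
Hence $P_k\in\cH_{z^d}$.

By Lemma \ref{limit}(1), the limits exist, and $h_\tau$ is a marked conjugacy from $P$ to $f_\tau$ whose dilatation is bounded independently of $\tau$.
In particular $f_\tau$ is a simple cusp.
Each $h_{P_k}$ is conformal on the basin of $0$, so $h_\tau$ is holomorphic on $\Omega_P^\tau$ by Lemma \ref{forms}.
These sets exhaust $\Omega_P$, and Lemma \ref{limit}(2) gives the convergence as $\tau\to0$.

Join $c_1$ to $c_2$ by a smooth path $\gamma$ in $\Omega_P$.
By the convergence just proved and \S\ref{ss:horn}, the functions $w_{f_\tau}\circ h_\tau$, normalised at $c_1$, are uniformly bounded on $\gamma$ for small $\tau$.
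Hence $\gamma\subset\Omega_P^\tau$ and $h_\tau(\gamma)\subset\Omega_{f_\tau}^\tau$ for small $\tau$.
Fix such a $\tau$.

The map $h_{P_k}$ is a conformal conjugacy between the attracting basins of $P_k$ and $\chi_{z^d,E}(P_k)$.
So the multipliers at $0$ agree, and $\chi_{z^d,E}(P_k)\to f_\tau$ with phase $\tau$ along the subsequence.
For the same reason, $h_{P_k}$ pulls back the form $\eta_k$ of $\chi_{z^d,E}(P_k)$ to that of $P_k$.
Integrate this identity along $\gamma$.
Since $h_{P_k}\to h_\tau$ as holomorphic maps near $\gamma$, Lemma \ref{forms} allows us to pass to the limit on both sides.
By \eqref{eq:period}, the result is \eqref{eq:invariant}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $E$ and $\tE$ are equivalent.
Then we may take $\theta$ to be conformal near $\T$.
Every $h_f$ is now holomorphic inside $\psi_f(\{|z|=\rho\})$, for a fixed $\rho>1$.
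If $f_k\to f$, any limit of $h_{f_k}$ given by Lemma \ref{limit}(1) is holomorphic near $K_f$, and so equals $h_f$.
Thus $\chi$ is continuous on all of $\cC_E$.

Next let $E$ and $\tE$ be arbitrary, and let $f\in\cC_E$ be any simple cusp.
Put $P=\chi_{E,z^d}(f)$.
Apply Lemma \ref{transfer} to both $E$ and $\tE$, using the same subsequence for the two at each $\tau$.
We obtain $(f_\tau,h_\tau)$ and $(\tf_\tau,\tilde h_\tau)$ with
\begin{equation}\label{eq:pairs}
(f_\tau,\tf_\tau)\in\cR,\qquad (f_\tau,\tf_\tau)\to(f,\chi(f))\quad\text{as }\tau\to0 .
\end{equation}
Since $\cR$ is closed, we conclude that
\begin{equation}\label{eq:radial}
(f,\chi(f))\in\cR\qquad\text{for every simple cusp }f\in\cC_E .
\end{equation}
In particular, all simple cusps lie in $\partial_E$.
Generic ones exist by Lemma \ref{existence}.

Now assume that $E$ and $\tE$ are not equivalent.
Let $\mathcal O$ be a non-empty open subset of the set of generic simple cusps in $\cC_E$.
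By Theorem \ref{rigidity}, the function $n(\cdot)$ is finite on $\mathcal O$.
Choose $f\in\mathcal O$ at which it takes its least value $n$, and form $P$, $f_\tau$ and $\tf_\tau$ as above.
For small $\tau$ we have $f_\tau\in\mathcal O$, and so $n(f_\tau)\geq n$.
We claim that
\begin{equation}\label{eq:claim}
\tf_\tau\neq\chi(f_\tau)\qquad\text{for all sufficiently small }\tau\neq0 .
\end{equation}
By \eqref{eq:pairs} and \eqref{eq:radial}, both of these maps are cluster values at $f_\tau$.
So the claim will prove the theorem.

Suppose that $\tf_\tau=\chi(f_\tau)$ along a sequence $\tau\to0$.
Choose critical points $c_1,c_2$ of $P$ for which $v=w_P(c_2)/w_P(c_1)$ satisfies $|v|\neq1$.

We first check that the labels of the critical points agree.
The point $h_{f_\tau}(h_\tau(c_j))$ is a critical point of $\tf_\tau$, so it equals $\tilde h_\tau(c)$ for some critical point $c$ of $P$.
By Corollary \ref{continuity} and Lemma \ref{transfer}, it has the same limit as $\tilde h_\tau(c_j)$.
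The maps $\tilde h_\tau$ converge to a homeomorphism, and so $c=c_j$ for small $\tau$.

Normalise the Fatou coordinates of $f_\tau$ and $\tf_\tau$ to vanish at $h_\tau(c_1)$ and $\tilde h_\tau(c_1)$ respectively.
By what we have just checked, they are matched, and
\[
w_{f_\tau}(h_\tau(c_2))=w_{\tf_\tau}(\tilde h_\tau(c_2))=:v_\tau .
\]
By \S\ref{ss:horn}, we have $v_\tau\to v$, and the horn maps of $f_\tau$ and $\tf_\tau$ converge to those of $f$ and $\chi(f)$.
In particular they satisfy \eqref{eq:small} with a common $r$, and
\[
a_n(f_\tau)-a_n(\tf_\tau)\ \longrightarrow\ \delta:=a_n(f)-a_n(\chi(f))\neq0 .
\]
Their coefficients of order less than $n$ agree, because $n(f_\tau)\geq n$.
Applying Lemma \ref{expansion} at $u=\tau v_\tau$ and at $u=\tau$, we obtain
\[
\frac{R(f_\tau,h_\tau(c_1),h_\tau(c_2);\tau)}{R(\tf_\tau,\tilde h_\tau(c_1),\tilde h_\tau(c_2);\tau)}
=1+\tau^{n-1}\bigl(\delta\,(v^{n-1}-1)+o(1)\bigr).
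\]
Since $\delta\neq0$ and $|v|\neq1$, the right side differs from $1$ for small $\tau$.
On the other hand, by \eqref{eq:invariant}, the numerator and the denominator on the left both equal $R(P,c_1,c_2;\tau)$.
This contradiction proves \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Blaschke}]
Distinct elements of $\cB_d$ are not equivalent, so \eqref{eq:claim} holds with $E=A$ and $\tE=\tilde A$.
Both $\tf_\tau$ and $\chi(f_\tau)$ are cluster values at $f_\tau$.
It remains to see that they are not M\"obius conjugate for small $\tau$.

A M\"obius conjugacy between simple cusps in $\cC_{\tilde A}$ fixes the parabolic point $0$ and the attracting point $\infty$.
So it has the form $z\mapsto cz$.
The normalisation of the maps $\psi$ shows that $|c|=1$ and that $z\mapsto cz$ commutes with $\tilde A$.
Hence $c$ is one of the finitely many fixed points of $\tilde A$.

If the two maps were conjugate along a sequence $\tau\to0$, we could therefore assume that $c$ is constant, and $c\neq1$ by \eqref{eq:claim}.
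Both maps tend to $\chi(f)$, so $\chi(f)(z)=z+az^2+\cdots$ would commute with $z\mapsto cz$.
This is impossible, since $a\neq0$.
\end{proof}

The role of the mapping class group is played here by the cyclic group of order $d-1$ which changes the marking.
Its generator is $s(B)(z)=\xi^{-1}B(\xi z)$, where $\xi$ is the fixed point of $B$ which follows $1$ on $\T$.

\begin{corollary}
Let $d\geq3$ and $A\in\cB_d$.
The map $F(A,B)\mapsto F(A,s^jB)$ always extends to a homeomorphism of the reduced compactification.
It extends continuously to $\overline{\cH_A}$ if and only if $s^jA=A$.
\end{corollary}
\begin{proof}
The map $F(A,B)\mapsto F(s^jA,s^jB)$ is conjugation by a rotation which depends only on $A$ and $j$.
It therefore extends to a homeomorphism $\overline{\cH_A}\to\overline{\cH_{s^jA}}$ preserving $\sim$.
Compose it with the natural map $\cH_{s^jA}\to\cH_A$, and apply Theorems \ref{independence} and \ref{main}.
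\end{proof}

\begin{remark}
The assumption $d\geq3$ is necessary, since straightening is continuous in degree two (\cite{DH}).
In our proof it is used only in Lemma \ref{existence}, to provide a second critical point.
Theorem \ref{main} concerns the natural map.
We do not decide whether boundaries with different basepoints can be homeomorphic in some other way, and we do not give a combinatorial model for the reduced boundary.
\end{remark}

\begin{thebibliography}{CWY}
\bibitem[CWY]{CWY} J. Cao, X. Wang and Y. Yin, \emph{Boundary of the central hyperbolic component I, II}, preprints.
\bibitem[Do]{Do} A. Douady, \emph{Does a Julia set depend continuously on the polynomial?}, Complex dynamical systems, Proc. Sympos. Appl. Math. 49, Amer. Math. Soc., 1994, 91--138.
\bibitem[DH1]{Or} A. Douady and J. H. Hubbard, \emph{\'Etude dynamique des polyn\^omes complexes I, II}, Publ. Math. Orsay, 1984--85.
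\bibitem[DH2]{DH} A. Douady and J. H. Hubbard, \emph{On the dynamics of polynomial-like mappings}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985), 287--343.
\bibitem[In]{In} H. Inou, \emph{Combinatorics and topology of straightening maps II: discontinuity}, arXiv:0903.4289.
\bibitem[IM]{IM} H. Inou and S. Mukherjee, \emph{Discontinuity of straightening in anti-holomorphic dynamics: I}, Trans. Amer. Math. Soc. 374 (2021).
\bibitem[KT]{KT} S. Kerckhoff and W. Thurston, \emph{Non-continuity of the action of the modular group at Bers' boundary of Teichm\"uller space}, Invent. Math. 100 (1990), 25--47.
\bibitem[LM]{LM} L. Lomonaco and S. Mukherjee, \emph{A rigidity result for some parabolic germs}, Indiana Univ. Math. J. 67 (2018).
\bibitem[Lu]{Lu} Y. Luo, \emph{On geometrically finite degenerations I: boundaries of main hyperbolic components}, J. Eur. Math. Soc. 26 (2024).
\bibitem[LMM]{LMM} Y. Luo, M. Mj and S. Mukherjee, \emph{Teichm\"uller spaces, polynomial loci, and degeneration in spaces of algebraic correspondences}, arXiv:2504.13107.
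\bibitem[Mc1]{McA} C. McMullen, \emph{Automorphisms of rational maps}, Holomorphic functions and moduli I, MSRI Publ. 10, Springer, 1988, 31--60.
\bibitem[Mc2]{McP} C. McMullen, \emph{Rational maps and Teichm\"uller space}, Problems in holomorphic dynamics, Stony Brook IMS preprint 1992/7; also in Linear and complex analysis problem book 3, Lecture Notes in Math. 1574, Springer, 1994.
\bibitem[Mi]{Mi} J. Milnor, \emph{Dynamics in one complex variable}, third edition, Ann. of Math. Stud. 160, Princeton Univ. Press, 2006.
\bibitem[Oh]{Oh} K. Ohshika, \emph{Reduced Bers boundaries of Teichm\"uller spaces}, Ann. Inst. Fourier 64 (2014), 145--176.
\bibitem[Sh1]{ShH} M. Shishikura, \emph{The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets}, Ann. of Math. 147 (1998), 225--267.
\bibitem[Sh2]{Sh} M. Shishikura, \emph{Bifurcation of parabolic fixed points}, The Mandelbrot set, theme and variations, London Math. Soc. Lecture Note Ser. 274, Cambridge Univ. Press, 2000, 325--363.
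\bibitem[SS]{SS} M. Shub and D. Sullivan, \emph{Expanding endomorphisms of the circle revisited}, Ergodic Theory Dynam. Systems 5 (1985), 285--289.
\bibitem[Ur]{Ur} M. Urba\'nski, \emph{Rational functions with no recurrent critical points}, Ergodic Theory Dynam. Systems 14 (1994), 391--414.
\end{thebibliography}
\end{document}
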